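# The critical point of the two-dimensional random-cluster model with cluster weight slightly below one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the random-cluster model on the square lattice with cluster weight $q<1$, where the FKG inequality fails. For all $q$ close enough to $1$, we prove that there is a single phase transition, that it takes place at the self-dual point $\sqrt q/(1+\sqrt q)$, and that it is sharp. The correlation length is at most a power of the inverse distance to this point. The proof analyses Russo's formula scale by scale.

**Contents.** 1 Introduction. 2 Preliminaries. 3 Mixing property. 4 Connection lemma. 5 Crossings of tubes. 6 Fence argument. 7 Extension argument. 8 Branching argument. 9 Russo's formula below $q=1$. 10 Proof of Theorem 1.1.

## 1 Introduction

Let $\Lambda$ be a finite subgraph of $\mathbf Z^2$ with edge set $E$. A configuration $\omega\in\{0,1\}^E$ declares each edge open ($\omega_e=1$) or closed. A boundary vertex is a vertex of $\Lambda$ incident to an edge outside $E$. A boundary condition $\xi$ is any partition of the boundary vertices, planar or not. Let $k^\xi(\omega)$ be the number of open clusters after each class of $\xi$ has been identified to a point. For $0<p<1$ and $q>0$, the random-cluster measure is
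$$
\phi^\xi_{\Lambda,p,q}(\omega)=Z^{-1}p^{|\omega|}(1-p)^{|E|-|\omega|}q^{k^\xi(\omega)} .
$$
A *limit measure* is a weak limit of such measures as $\Lambda\uparrow\mathbf Z^2$. A dual edge is called dual-open if it crosses a closed edge. The model is self-dual at
$$
p_{\rm sd}=\frac{\sqrt q}{1+\sqrt q}.
$$
Let $\mathcal A_n$ be the event that an open path joins the origin to the boundary of $[-n,n]^2$. Let $\mathcal A_n^*$ be the event that a dual-open path joins $(\frac12,\frac12)$ to the outside of this square.

The phase transition is expected to be sharp and to occur at $p_{\rm sd}$ for every $q>0$. This was proved by Kesten [K80] for $q=1$ and by Beffara and Duminil-Copin [BD] for $q\ge1$; see also [DRT]. These proofs use positive association.

For $q<1$ the conjecture has remained open (see [KK]), and even the existence of a single critical point was not known. Comparison with independent percolation shows that the model is subcritical for $p<q/(1+q)$ and supercritical for $p>1/2$ (see [G]). Beffara, Faipeur and Oke [BFO] enlarged these two regions, but an interval around $p_{\rm sd}$ remained. Klausen and Kravitz [KK] proved a half-plane non-coexistence theorem which applies to this model. A recent preprint [O] establishes convergence of the interface to SLE for every $0<q<1$, at the single value $p=p_{\rm sd}$.

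We prove the conjecture for an interval of values of $q$ below $1$.

**Theorem 1.1.** *There exist $q_0<1$ and $\bar\nu<\infty$ with the following property. For every $q\in(q_0,1)$ there are $c,C>0$ such that, for all $n\geq 1$, all $\Lambda\supset[-2n,2n]^2$ and all $\xi$:*

1. *if $p<p_{\rm sd}$, then $\phi^\xi_{\Lambda,p,q}(\mathcal A_n)\le C\exp\{-c(p_{\rm sd}-p)^{\bar\nu}n\}$;*
2. *if $p>p_{\rm sd}$, then $\phi^\xi_{\Lambda,p,q}(\mathcal A^*_n)\le C\exp\{-c(p-p_{\rm sd})^{\bar\nu}n\}$;*
3. *if $p=p_{\rm sd}$, then both probabilities are at most $Cn^{-c}$.*

*In particular, under every limit measure there is almost surely no infinite open cluster if $p\le p_{\rm sd}$, and there is almost surely one if $p>p_{\rm sd}$.*

The main content is in statements 1 and 2; statement 3 is a by-product. The constant $q_0$ is not explicit, and the range $q\le q_0$ remains open.

The method comes from the work of Higuchi, Takei and Zhang [HTZ], who carried Kesten's near-critical theory [K87] over to Ising percolation. For a dependent measure, the derivative of a crossing probability is a sum of covariances. They estimate each covariance scale by scale, using an extension argument for pivotal boxes. Independence is replaced there by a connection lemma which is uniform in the conditioning.

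In [HTZ] the covariances are positive by the FKG inequality, and the dependence decays exponentially. Neither fact is available here. Every scale contributes a small relative error whose sign we do not control, and the number of scales is unbounded. We show that the error made at one scale is absorbed at the next, because averaging over an annulus turns an increasing function into a *strictly* increasing one (Lemma 7.1 and Proposition 9.2).

Several other ideas are borrowed. The induction on quads with arbitrary boundary conditions is due to Beffara and Gayet [BG], who apply it to models with fast decorrelation; here the mixing must be proved within the induction. We also use disagreement percolation [BM], the perturbation of the sides of a quad [SS], and the faces of [GPS]. For $q\geq 1$, a near-critical theory based on covariances was developed in [DM].

## 2 Preliminaries

### 2.1 Cells and quads

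Tile the plane by octagons centred at the vertices and faces of $\mathbf Z^2$ and by squares centred at the midpoints of its edges. We call the tiles *cells*. Vertex cells are black, face cells are white, and an edge cell is black if the edge is open and white otherwise. A path is a sequence of adjacent cells. Thus black paths are open paths and white paths are dual-open paths. Three cells meet at each corner, so the *interfaces* between black and white are disjoint simple curves.

Let $B_r(x)$ be the set of cells meeting the Euclidean disc of radius $r$ about $x$, and let $B_r=B_r(0)$. We ignore roundings and displacements by a bounded number of cells.

A *quad* is a set of cells forming a closed topological disc whose boundary is divided into left, bottom, right and top arcs. A *crossing* is a path in the quad from left to right. A quad has either a black crossing or a white top–bottom path, but not both. Let $d_\leftrightarrow$ and $d_\updownarrow$ be the least diameters of a left–right path and of a top–bottom path in the quad, regardless of colour.

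The lowest black crossing is determined by the cells on and below it, and similarly for other extremal paths. If the region beyond such a path is disconnected, we always mean its component joining the two arcs under discussion.

A *measure on* a set of cells means a random-cluster measure on its edges with an arbitrary boundary condition. Conditioning on some cells gives a measure on the remaining ones. A quad on a torus lifts to the plane, so estimates for measures on quads apply to it as well.

### 2.2 Range of the parameters

Put $\varepsilon=1-q$ and $I_0=[\frac12-\varepsilon,\frac12+\varepsilon]$, so that $p_{\rm sd}\in I_0$. Given all other edges, an edge is open with probability
$$
p\quad\text{or}\quad \frac{p}{p+q(1-p)}. \tag{2.1}
$$
For $p\notin I_0$, both numbers lie on the same side of $\frac12$ and are bounded away from it in terms of $q$. Theorem 1.1 then follows from [K80] by stochastic comparison. We therefore assume $p\in I_0$.

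We write $o(1)$ for a quantity which tends to $0$ as $\varepsilon\to0$, uniformly in $p\in I_0$ and in all scales, positions and boundary conditions allowed by the statement. It may depend on parameters which have been fixed. We shall require $\varepsilon$ to be small only finitely many times. By (2.1),
$$
\text{on a bounded number of cells, every measure is within $o(1)$ of Bernoulli}(\tfrac12). \tag{2.2}
$$

For each $p$, fix a subsequential limit $\phi$ of the random-cluster measures on square tori. It has all the symmetries of $\mathbf Z^2$. Its restriction to a finite set is a mixture of measures on that set.

### 2.3 Crossing probabilities

Let $c_0>0$ be a constant, to be chosen in Section 10. Unless stated otherwise, $c,C,\alpha,\zeta$ denote positive constants depending only on $c_0$. We use two hypotheses, each of them for both colours.

* $(\mathrm C_\rho)$: for $100\le r\le\rho$, the $\phi$-probability of a circuit of the given colour in $B_{2r}\setminus B_r$ surrounding $B_r$ is at least $2c_0$.
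* $(\mathrm Q_\rho)$: for $100\le r\le\rho$, under any measure on a quad with $d_\updownarrow\le r$ and $d_\leftrightarrow\ge20r$, a crossing of the given colour has probability at most $1-c_0$.

We assume $(\mathrm Q_\rho)$ up to Proposition 4.2. Corollary 4.3 will derive it from $(\mathrm C_\rho)$. The next three lemmas hold for both colours.

**Lemma 2.1.** *Under any measure on a quad with $d_\updownarrow\le r$ and $d_\leftrightarrow\ge R$, where $r\geq1$, a black crossing has probability at most $C(r/\min\{R,\rho\})^\alpha$.*

*Proof.* We may assume $r\ge100$ and $100r\le R\le\rho$. Take a top–bottom path $\sigma$ of diameter at most $r$ and a point $x$ of $\sigma$. One of the two arcs, say the right one, cannot be reached from $\sigma$ inside $Q\cap B_{R/5}(x)$.

For $2r\le t\le R/5$, an arc of $\partial B_t(x)$ separates the right arc from the component of $Q\cap B_t(x)$ containing $\sigma$. This crosscut joins top to bottom. The crosscuts with $t=2r\cdot100^i$ cut out disjoint quads with $d_\updownarrow\le3t$ and $d_\leftrightarrow\ge60t$. A crossing of $Q$ crosses all of them. Apply $(\mathrm Q_\rho)$ to them in turn. ∎

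**Lemma 2.2.** *Let $r\le10\rho$. Under any measure on $B_{2r}$, the maximal number of disjoint black paths of diameter at least $r/10$ in $B_r$ has an exponential tail, uniformly in $r$.*

*Proof.* Consider a quad whose left arc has diameter at most $t\in[100,\rho]$ and with $d_\leftrightarrow\ge20t$. The part above a crossing has the same properties. By $(\mathrm Q_\rho)$, the number of disjoint black crossings is therefore dominated by a geometric variable.

Each path in the statement crosses one of boundedly many rectangles of width $r/100$. Divide the side from which it starts into boundedly many short arcs, and apply the preceding bound to each. ∎

The next lemma allows arbitrarily many thin channels. A set of cells has *no holes* if its complement is connected.

**Lemma 2.3.** *Let $D$ be a set of cells with no holes, contained in a disc of radius $\ell\le\rho$. Under any measure on $D$, the expected number of black clusters of $D$ with diameter at least $\ell/10$ is at most $C$.*

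*Proof.* $1^\circ)$ We may assume that $\ell$ is large. By covering and symmetry, it suffices to count the clusters which cross the strip $|x^1|\le w$, where $w=\ell/100$. For each integer $t$, fix a line $L_t$ made of cell sides and staying within distance $1$ of $\{x^1=t\}$, these lines being translates of one another. The components of $L_t\cap\operatorname{int}D$ are crosscuts.

Let a black path go from $z$, on the left of the strip, to $z'$, on its right. The component of $D$ containing it is simply connected. Hence, for $|t|<w$, some crosscut on $L_t$ separates $z$ from $z'$. Let $\sigma_t$ be the first one as seen from $z$. The $\sigma_t$ occur in the order of $t$. Indeed, if $t'<t$, some crosscut on $L_{t'}$ separates $z$ from $\sigma_t$, and hence from $z'$.

$2^\circ)$ For $j\ge1$ let $s_j=\lceil4^{-j}w\rceil$. Let $J_j$ be the set of multiples of $s_j$ in $[(1-2^{-j})w,(1-2^{-j-1})w]$. Take the least $j$ such that $\sigma_b$ has length at least $s_j/4$ for some $b\in J_j$. It exists, because the condition holds when $s_j=1$. Given $j$, there are at most $C8^j$ possibilities for $\sigma_b$.

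Define $j'$ and $\sigma_a$ in the same way with $-J_{j'}$, and put $m=\max\{j,j'\}$. The path crosses the quad $Q$ between $\sigma_a$ and $\sigma_b$. At most $C64^m$ quads can arise with a given $m$.

$3^\circ)$ Suppose that $m\ge2$, and say $m=j$. The crosscuts $\sigma_t$ with $t\in J_{m-1}$ have length less than $s_{m-1}$ and separate $\sigma_a$ from $\sigma_b$. Keeping one in every $3000$, we obtain at least $c2^m-1$ disjoint quads to which $(\mathrm Q_\rho)$ applies. So $Q$ is crossed with probability at most $Ce^{-c2^m}$.

The same bound holds for the part of $Q$ above any crossing. For large $m$, the expected number of disjoint black crossings of $Q$ is thus at most $Ce^{-c2^m}$. For bounded $m$ it is at most $C$: we have $d_\leftrightarrow(Q)\ge w$, and we divide $\sigma_a$ into short arcs as in Lemma 2.2.

Distinct clusters give disjoint crossings, and $\sum_m64^me^{-c2^m}<\infty$. ∎

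## 3 Mixing property

**Proposition 3.1.** *Fix $M$. Let $d\le M\rho$, and let $S$ be a set of cells of diameter at most $Md$. Any two measures on sets containing the $d$-neighbourhood of $S$ agree on $S$ up to $o(1)$ in total variation. In particular, they agree with $\phi$ on $S$ up to $o(1)$.*

### 3.1 Environments

An *$\ell$-environment* is a coloured set $O$ of cells, with finite complement, all of whose components have diameter at least $\ell$. Let $\mu_O$ be the measure on the complement of $O$ for which all black cells of $O$ are wired together. Under $\mu_O$, different components of the complement are independent.

To *explore* a point $z\in\ell\mathbf Z^2$, we reveal $B_\ell(z)\setminus O$, the black clusters of $B_{2\ell}(z)\setminus O$ which meet $B_\ell(z)$, and the neighbours of these clusters in $B_{2\ell}(z)$. Adding the revealed cells to $O$ gives another $\ell$-environment. A revealed cluster is called *long* if it reaches $\partial B_{2\ell}(z)$. For $\ell\le\rho$ we have two facts.

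* **(E1)** Given the past, the expected number of long clusters found in one exploration is at most $C$.

  Indeed, the part of $B_{2\ell}(z)\setminus O$ in a disc of radius $\ell/3$ has no holes, so Lemma 2.3 applies.

* **(E2)** Start from $\mu_O$, and suppose that several explorations have produced the environment $O'$ and $n$ long clusters in all. The conditional law of the remaining cells has density between $q^{n+1}$ and $q^{-n-1}$ with respect to $\mu_{O'}$.

  Indeed, a black cell of $O'$ with an unrevealed neighbour lies in $O$ or in a long cluster. So the true boundary condition splits the wired class into at most $n+1$ classes.

Put $\delta=10^{-4}$ and consider the following statement.

* $(\mathrm S_\ell)$: if two $\ell$-environments agree in $B_{7\ell}(z)$, their measures agree on $B_{2\ell}(z)$ up to $\delta$ in total variation.

**Lemma 3.2.** *Fix $M,L\geq 20$. Assume $(\mathrm S_\ell)$ for some $\ell\in[100,\rho]$. If $S$ has diameter at most $M\ell$, and two $\ell$-environments agree within distance $L\ell$ of $S$, then their measures agree on $S$ up to $CM^22^{-L/13}+o(1)$, with an absolute constant $C$.*

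*Proof.* Initially let $\mathcal D$ be the set of points of $\ell\mathbf Z^2$ at distance at least $(L-1)\ell$ from $S$. As long as there is an unexplored $z\in\ell\mathbf Z^2$ with $\operatorname{dist}(z,\mathcal D)\in[10\ell,13\ell]$, explore it in both copies, using a maximal coupling of the two conditional laws. If the outcomes differ, say that $z$ *fails* and add it to $\mathcal D$.

Abandon the procedure if either copy has more than $\varepsilon^{-1/2}$ long clusters. There are at most $C(M+L)^2$ steps, so by (E1) this has probability $o(1)$.

At all times the two environments agree outside the $2\ell$-neighbourhood of $\mathcal D$. By $(\mathrm S_\ell)$ and (E2), each step therefore fails with conditional probability at most $\delta+o(1)\le2\delta$.

Every failed point is joined to the initial set by a chain of failed points with steps at most $13\ell$. A point has at most $27^2$ possible neighbours in such a chain, and $27^2\cdot2\delta<\frac12$. Hence the final set $\mathcal D$ comes within $14\ell$ of $S$ with probability at most $CM^22^{-L/13}$.

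Suppose that it does not. At the end, all cells at distance between $11\ell$ and $12\ell$ from $\mathcal D$ belong to both environments. So the unrevealed components meeting $S$ are the same in the two copies, and they have the same colours around them. The measures of the two final environments coincide on these components. The true conditional laws differ from these measures by $o(1)$, by (E2). ∎

### 3.2 Proof of Proposition 3.1

$1^\circ)$ We show that $(\mathrm S_\ell)$ holds for all $\ell\le\rho$ when $\varepsilon$ is small. Let $L_0$ be a large absolute constant. For $\ell<100L_0$, use (2.2).

For larger $\ell$, an $\ell$-environment is also an $\lfloor\ell/L_0\rfloor$-environment. Apply Lemma 3.2 at this smaller scale, with $S=B_{2\ell}(z)$, $M=5L_0$ and $L=4L_0$. The resulting bound is $CL_0^22^{-4L_0/13}+o(1)$. This is at most $\delta$ if $L_0$ is large and then $\varepsilon$ is small. The claim follows by induction.

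$2^\circ)$ Take $L\ge M$ large and put $\ell=\lfloor d/(10L)\rfloor$. If $\ell<100$, use (2.2). Otherwise let $O$ be the union of the sets $B_\ell(z)$ with $z\in\ell\mathbf Z^2$ and $\operatorname{dist}(z,S)\ge d/2$.

In each copy, condition on $O$ and then explore every $z$ for which $B_\ell(z)$ contains a cell outside $O$ adjacent to $O$. Afterwards, only black cells of long clusters have unrevealed neighbours. So the conclusion of (E2) holds, whatever the original boundary condition was. By (E1), each conditional law is within $o(1)$ of the measure of its environment, except on an event of probability $o(1)$.

Both environments are empty within distance $L\ell$ of $S$. Lemma 3.2 gives the bound $C(ML)^22^{-L/13}+o(1)$, and $L$ is arbitrary. ∎

### 3.3 Ratio form

Let $\pi_r$ be the partition of the boundary vertices of $B_r$ induced by the open edges of $B_r$.

**Corollary 3.3** (cf. [A])**.** *Let $r\le\rho$, and take two measures on $B_{2r}$. The density of one with respect to the other on $B_r$ is a function of $\pi_r$, and it equals $1+o(1)$ uniformly.*

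*Proof.* Let $Z(\pi,\xi)$ be the partition function of $B_{2r}\setminus B_r$ with boundary conditions $\pi$ inside and $\xi$ outside. The density is a constant multiple of $Z(\pi_r,\xi)/Z(\pi_r,\xi')$. So it suffices to prove
$$
\frac{Z(\pi,\xi)Z(\pi',\xi')}{Z(\pi,\xi')Z(\pi',\xi)}=1+o(1). \tag{3.1}
$$

Let $m$ be a configuration in the middle third of the ring, and let $n(m)$ be the number of black clusters crossing this third. Write $P_{\pi,\xi}(m)$ for its probability. The two sides of the middle third interact only through the crossing clusters. Hence there are functions $Z_1,Z_2$ such that
$$
Z(\pi,\xi)P_{\pi,\xi}(m)=Z_1(\pi,m)Z_2(\xi,m)\,q^{O(n(m))}.
$$
By Proposition 3.1 and Lemma 2.2, there is an $m$ with $n(m)\le\varepsilon^{-1/2}$ whose four probabilities have ratios $1+o(1)$. This gives (3.1). ∎

## 4 Connection lemma

The *$\ell$-layer* of an arc of a quad is the union of the paths of diameter at most $\ell$ in the quad which start on that arc.

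**Lemma 4.1** (cf. [SS], [BG])**.** *Let $d_\leftrightarrow(Q)\ge s$, where $1000\le10\ell\le s\le\rho$, and let $W\subset Q$. Consider the event that $Q$ has a black crossing avoiding $W$, but none which also avoids the $\ell$-layers of the top and bottom. Under any measure on $Q$ it has probability at most $C(\ell/s)^\alpha$. The same holds with the colours exchanged.*

*Proof.* Let $\mathcal S$ be the family of paths of diameter at most $\ell$ which start on the top and cannot be joined to the right arc by a path of diameter less than $s/3$. There are three analogous families, with bottom in place of top or left in place of right. Since $d_\leftrightarrow\ge s$, the four families cover both layers. As $W$ is arbitrary, it suffices to bound the effect of adding $U=\bigcup\mathcal S$ to $W$.

Recolour $W\cup U$ white. On the event in question, the new configuration has a white top–bottom path. Condition on the leftmost one, $\Gamma$. It must meet $U$. Let $y$ be its last cell in $U$, and let $\sigma\in\mathcal S$ contain $y$.

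Choose a top–bottom path $\Gamma'$ consisting of a part of $\sigma$ followed by a part of $\Gamma$ after $y$. It is white in the new configuration, so the region to its right is unrevealed. A black crossing avoiding $W$ must meet $\Gamma'$, and it can do so only in $\sigma$. After its last visit, it goes from $\sigma$ to the right arc inside this region. It thus crosses an unrevealed quad with $d_\updownarrow\le\ell$ and $d_\leftrightarrow\ge s/3$. Apply Lemma 2.1. ∎

**Proposition 4.2** (Connection lemma; cf. [HTZ] Lemma 3.1)**.** *Fix $M$. Let $s\le M\rho$, let $B$ be a disc of radius at most $Ms$, and let $Q$ be a quad with $\max\{d_\leftrightarrow,d_\updownarrow\}\ge s$. For every measure $\mu$ on $Q$,*
$$
\mu(Q\text{ has a black crossing})\ge\phi(Q\text{ has a black crossing inside }B)-o(1).
$$
*The same holds for white.*

*Proof.* Take $K\ge M$ large, and put $s_1=s/K$ and $\ell=s/K^2$. If $\ell<100$, use (2.2). If $d_\updownarrow<s_1$, then the probability on the right is at most $C(M/K)^\alpha$, by Lemma 2.1. If $d_\leftrightarrow<s_1$, the same lemma for white top–bottom paths shows that the left side is at least $1-C(M/K)^\alpha$. So assume that both distances are at least $s_1$.

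Let $S$ be the set of cells of $Q\cap B$ lying in none of the four $\ell$-layers. These cells are at distance at least $\ell/2$ from the complement of $Q$. Let $E$ be the event that there is a left–right path each of whose cells is either a black cell of $S$ or a cell of the left or right layer. Lemma 4.1 with $W=Q\setminus B$ gives
$$
\phi(E)\ge\phi(Q\text{ has a black crossing inside }B)-CK^{-\alpha}.
$$
The event $E$ depends only on $S$, so $\mu(E)\ge\phi(E)-o(1)$ by Proposition 3.1.

On $E$, no white top–bottom path avoids the left and right layers. Lemma 4.1, with colours and directions exchanged, gives $\mu(Q\text{ has a black crossing})\ge\mu(E)-CK^{-\alpha}$. Since $K$ is arbitrary, the proof is complete. ∎

**Corollary 4.3.** *If $\varepsilon$ is small in terms of $c_0$, then $(\mathrm C_\rho)$ implies $(\mathrm Q_\rho)$ for every $\rho$.*

*Proof.* Assume $(\mathrm Q_{\rho'})$, which is empty for $\rho'<100$, and let $100\le r\le\min\{2\rho',\rho\}$. Suppose $d_\updownarrow(Q)\le r$ and $d_\leftrightarrow(Q)\ge20r$. Centre the annulus $B_{2r}\setminus B_r$ on a top–bottom path of diameter at most $r$.

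Every left–right path of $Q$ crosses this annulus. So a white circuit in it contains a top–bottom path of $Q$. By Proposition 4.2, a white top–bottom path exists with probability at least $2c_0-o(1)\ge c_0$. The other colour is treated in the same way. The error is uniform in $\rho'$, so we conclude by induction. ∎

**From here to the end of Section 9 we assume $(\mathrm C_\rho)$.**

## 5 Crossings of tubes

Let $D_R^{\rm b}$ be the event that $B_{10R}$ contains a black path of diameter at least $R$, and define $D_R^{\rm w}$ similarly for white.

A *$K$-tube at scale $R$* is a union of at most $K$ axis-parallel rectangles $U_1,\dots,U_m$, in the plane or on a torus. They have a common width $w\in[R/K,R/2]$, with $w\ge10$, and lengths in $[3w,KR]$. Consecutive rectangles are perpendicular and overlap in a corner square, and the others are disjoint.

For a *closed* tube, $U_m$ and $U_1$ are also consecutive. We then require that $U_1$ and $U_{m-1}$ leave $U_m$ from the same long side. A closed tube may surround a disc or wind once around the torus.

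**Lemma 5.1.** *For $b>0$ and $K\geq 2$ there is $c(b,K)>0$, not depending on $c_0$, such that the following holds for small $\varepsilon$. Let $R\le\rho$ and $\phi(D^{\rm b}_R)\ge b$. Under any measure on a $K$-tube at scale $R$, with probability at least $c(b,K)$ there is a black path from one end to the other, or a black cycle running around the tube if it is closed. The same holds for white.*

*Proof.* We adapt the reflection arguments of [R], [BR], [W], using Proposition 4.2 in place of the FKG inequality. For bounded $R$, use (2.1). Let $h(u,v)$ be the $\phi$-probability of a horizontal black crossing of a $u\times v$ rectangle. Say that $x$ is *attained* if, for every $K'$, the numbers $h(xw,w)$ with $R/K'\le w\le R/2$ are bounded below in terms of $b,x,K'$ when $\varepsilon$ is small.

$1^\circ)$ The value $0.85$ is attained. Stop a path of diameter at least $R$ when its horizontal or vertical extent first reaches $0.9w$. It then crosses one of $C(R/w)^2$ congruent copies of a $0.85w\times w$ rectangle between its sides of length $w$. Use the union bound.

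$2^\circ)$ If $x\ge0.85$ is attained, then so is $x'=2x-1/(2x)$. Put $u=w/x$ and $U=[u-2xw,u]\times[0,2w]$.

With probability at least $h(xu,u)/2$, a black path in $[0,u]\times[0,w]$ joins the top to the right half of the bottom. Condition on the rightmost such path $\gamma$, and let $\gamma'$ be its reflection in $\{x^2=w\}$. The part of $U$ to the left of $\gamma\cup\gamma'$ is unrevealed and symmetric. Under $\phi$, a black path in it joins the left side of $U$ to $\gamma$ with probability at least $h(2xw,2w)/2$. Here $d_\leftrightarrow\ge2xw-u\ge w/2$, so Proposition 4.2 applies.

After a translation, we have a lower bound for the probability of the event $F$ that a black path in $[0,2x'w]\times[0,2w]$ joins the left side to the right half of the bottom.

Condition on the lowest path $\gamma$ realizing $F$. A path realizing the mirror image of $F$ must meet $\gamma$. So it crosses the unrevealed quad between $\gamma$ and the right side, for which $d_\updownarrow\ge w$. Proposition 4.2 gives $h(2x'w,2w)\ge\phi(F)(\phi(F)-o(1))$.

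The iterates $0.85,\ 1.11\ldots,\ 1.77\ldots$ tend to infinity. Hence every $x$ is attained.

$3^\circ)$ A single rectangle is now covered by Proposition 4.2. Suppose that $U_1\cup\dots\cup U_i$ is crossed. Condition on its crossing $\gamma$ farthest from the side on which $U_{i+1}$ leaves. A lengthwise crossing of $U_{i+1}$ contains a crossing of the unrevealed quad between $\gamma$ and the far end of $U_{i+1}$. Proposition 4.2 and induction settle open tubes.

For a closed tube, call *inner* the boundary component containing the side of $U_m$ from which its neighbours leave. Condition on the crossing $\gamma$ of $U_1\cup\dots\cup U_{m-1}$ farthest from the inner boundary. Cut the unrevealed region along a segment in $U_2$ running from the inner boundary to $\gamma$. We obtain a quad with $d_\updownarrow\ge w$ whose left and right arcs lie on the two parts of $\gamma$.

A lengthwise crossing of $U_m$ contains a crossing of this quad, and any crossing of the quad closes the cycle. Apply Proposition 4.2 once more. ∎

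By $(\mathrm C_\rho)$, the lemma applies to both colours with $b=2c_0$ whenever $100\le R\le\rho$.

## 6 Fence argument

Let $100\le r\le\rho/10$. The *inner exploration* $X$ reveals the cells of $B_{2r}\setminus B_r$ adjacent to $B_r$. It then follows each interface of this ring starting on $\partial B_r$, until the interface returns to $\partial B_r$ or reaches $\partial B_{2r}$. The endpoints on $\partial B_{2r}$ are called *tips*.

Two consecutive tips are joined by a path of revealed cells of one colour, called a *face* as in [GPS]. The colours of the faces alternate. The region between a face and the arc of $\partial B_{2r}$ joining its tips is unrevealed.

The *outer exploration* $Y$ reveals everything outside $B_{8r}$. It then follows in the same way the interfaces of $B_{8r}\setminus B_{4r}$ starting on $\partial B_{8r}$. Its tips lie on $\partial B_{4r}$.

An exploration is *$\kappa$-separated* if any two of its tips are at distance at least $\kappa r$.

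**Lemma 6.1** (cf. [K87] Lemma 2, [HTZ] Lemma 4.1)**.** *For every $\theta>0$ there is $\kappa>0$ such that, under any measure on its ring, each exploration is $\kappa$-separated with probability at least $1-\theta$.*

*Proof.* Let $\Sigma$ be half of the annulus of thickness $r/2$ which lies in the ring along the circle of the tips. Let $I$ be its side on this circle, $I'$ the middle half of $I$, and $J$ the rest of its boundary. With eight rotated copies of $\Sigma$, any two close tips lie in a common $I'$.

Each tip in $I'$ is the end of an interface of $\Sigma$ from $J$ to $I$. These interfaces can be found one at a time from left to right, leaving the region to the right of the last one unrevealed. By Lemma 2.2 there is an $n_0$ such that at most $n_0$ of them end in $I'$, except with probability $\theta/16$.

Suppose that one of them ends at $x\in I'$ and has, say, black on its right. If the next one ends within $\kappa r$ of $x$, then its right side is an unrevealed white path from $J$ to an arc of diameter $C\kappa r$ beside $x$. By Lemma 2.1 this has conditional probability at most $C\kappa^\alpha$. Choose $\kappa$ with $Cn_0\kappa^\alpha\le\theta/16$. ∎

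## 7 Extension argument

A pair $(\mu,f)$ is *admissible at scale $R$* if the following hold:

* $\mu$ is the random-cluster measure of a finite graph which contains $B_R$, attached to the rest of the graph only at its boundary vertices;
* $f$ takes values in $[0,1]$ and depends on the edges of $B_R$ only through $\pi_R$. It may depend arbitrarily on the other edges.

The pair is *increasing* if $f$ is nondecreasing in $\pi_R$, partitions being ordered by coarsening. Both properties pass to smaller scales. For an indicator $f$, we say that $B_s$ is *pivotal* if opening all its edges and closing all its edges give different values of $f$.

Let $(\mu,f)$ be admissible at scale $8r$, and let $\mathcal G$ denote the configuration outside $B_r$. Given $X$, a configuration in $B_r$ determines a partition $\tau$ of the black faces of $X$, namely by connection through $B_r$ and the revealed cells. Let $\mathcal T_X$ be the set of partitions which occur. Given $\mathcal G$, the function $f$ depends on $B_r$ only through $\tau$, and we write it as $f_{\mathcal G}(\tau)$. Put
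$$
F(\tau)=\mu[f_{\mathcal G}(\tau)\mid X,Y],\qquad \tau\in\mathcal T_X .
$$

Suppose now that $f$ is an increasing indicator. Then $F$ is nondecreasing. Let $\mathcal P$ be the event that $Y$ does not determine $f$. Off $\mathcal P$ the function $F$ is constant, and
$$
\{B_{4r}\text{ is pivotal}\}\subset\mathcal P\subset\{B_{8r}\text{ is pivotal}\}. \tag{7.1}
$$

**Lemma 7.1.** *For $\kappa>0$ there are $c(\kappa)\in(0,1)$ and $r(\kappa)$ such that the following holds for small $\varepsilon$. Let $r(\kappa)\le r\le\rho/10$. If $\mathcal P$ occurs and $X,Y$ are $\kappa$-separated, then*
$$
F(\tau')-F(\tau)\ge c(\kappa)\qquad\text{for all }\tau<\tau'\text{ in }\mathcal T_X .
$$

*Proof.* $1^\circ)$ Choose black faces $K_1,K_3$ of $X$ which are joined in $\tau'$ but not in $\tau$. Fix a configuration in $B_r$ giving $\tau$. By planar duality, in this configuration a white path joins two white faces $K_2,K_4$ and separates $K_1$ from $K_3$. We may take $K_1,\dots,K_4$ in counterclockwise order.

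$2^\circ)$ List the faces of $Y$ counterclockwise as $G_1,G_1^*,\dots,G_m,G_m^*$, the $G_i$ being black. Given $Y$, the function $f$ is a nondecreasing, nonconstant function of the partition of $\{G_1,\dots,G_m\}$ induced by the region which the faces enclose. Extend it to all partitions by taking the maximum over the finer partitions which occur, with value $0$ if there are none.

Let $\sigma_i$ be the partition whose classes are $\{G_1,\dots,G_i\}$ and singletons. Then $f(\sigma_1)=0$ and $f(\sigma_m)=1$. So there is an $i$ with $f(\sigma_i)=0$ and $f(\sigma_{i+1})=1$.

$3^\circ)$ Let $E$ be the event that the following connections occur in the unrevealed region outside $B_r$:

* black: $G_l$ to $G_{l+1}$ for $l<i$, $G_i$ to $K_1$, and $G_{i+1}$ to $K_3$;
* white: $G_l^*$ to $G_{l+1}^*$ for $i<l<m$, $G_i^*$ to $K_2$, and $G^*_{i+1}$ to $K_4$.

Suppose that $E$ occurs. With $\tau'$ inside, $G_1,\dots,G_{i+1}$ are joined, so $f_{\mathcal G}(\tau')=1$. With $\tau$ inside, $G_i^*,\dots,G_m^*$ are joined by white paths, which isolate each of $G_{i+1},\dots,G_m$. So $f_{\mathcal G}(\tau)=0$. It remains to bound $\mu(E\mid X,Y)$ from below.

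$4^\circ)$ There are at most $C/\kappa$ required connections, and they form a planar pattern. Since the tips are separated, we can draw for them disjoint corridors in $B_{4r}\setminus B_{2r}$, with width at least $c'(\kappa)r$ and length between $\kappa r/10$ and $C'(\kappa)r$. Each corridor ends radially on the arcs between the tips of its two faces.

Prolong the two sides of each end radially until they first hit the face. Together with the parts of the faces between the points hit, this bounds an unrevealed quad. These quads are disjoint and lie outside $B_r$.

Now prolong a corridor all the way to $B_r$ or to $\partial B_{8r}$, as appropriate at each end. The prolonged corridor contains a tube at scale $r$, with parameter depending only on $\kappa$, and every path through this tube contains a crossing of the quad. By Lemma 5.1 and Proposition 4.2, each quad is crossed in the required colour with probability bounded below in terms of $\kappa$, conditionally on everything outside it. Multiply these bounds. ∎

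## 8 Branching argument

**Lemma 8.1** (cf. [K87] Lemma 7, [HTZ] Lemma 9.1, [KSZ])**.** *There are $c>0$ and $\zeta\in(0,1)$ such that the following holds for small $\varepsilon$. For $1000\le s\le R/10$ and $R\le\rho$, there is an increasing pair $(\mu,f)$, admissible at scale $R$, with $f$ an indicator and*
$$
\mu(B_s\text{ is pivotal})\ge c\,(s/R)^{2-\zeta}.
$$

*Proof.* Let $\mu$ be the measure on the torus of side $100R$, and consider the square $Q=[-20R,20R]^2$.

$1^\circ)$ With probability at least $c$, the lowest black crossing $\gamma$ of $Q$ lies in the band $|x^2|\le10R$. To see this, condition on the highest white crossing of the lower half of the band and join it to the bottom of $Q$ by a white path. Then ask for a black crossing of the upper half of the band. Lemma 5.1 and Proposition 4.2 bound each step from below.

Cut $\gamma$ into consecutive pieces with diameters between $s/20$ and $s/10$. By Lemma 2.2 we may also require, keeping probability at least $c$, that every disc of radius $s$ contains at most $C\log(R/s)$ pieces. Condition on such a $\gamma$.

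$2^\circ)$ Let $\mathsf L$ and $\mathsf T$ be the left and right halves of the top of $Q$. A piece is *touched* if a white path above $\gamma$ joins it to $\mathsf T$. Drop vertical segments from the top at $x^1=-10R,\,0,\,10R$ until they hit $\gamma$. Call a piece *central* if it meets the part of $\gamma$ between the first and last of the three feet.

With conditional probability at least $c$, a black path joins the top to $\gamma$ between the first two segments, and a white path does so between the last two. Travel down the left side of $Q$ and then along $\gamma$. On this event, the first place joined to $\mathsf T$ by a white path belongs to a central piece.

Fix a central piece. If it is touched, condition on the rightmost white path joining it to $\mathsf T$. If the first place is in this piece, then by duality a black path joins $\mathsf L$ to the piece in the unrevealed region to the left of that white path. By Lemma 2.1, this has conditional probability at most $C(s/R)^\alpha$. Summing over the pieces, we get
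$$
c\le C(s/R)^\alpha\,\mu[\text{number of touched central pieces}\mid\gamma]. \tag{8.1}
$$

$3^\circ)$ Four arms of alternating colours start from a touched central piece and leave the disc of radius $3R$ about it. They are the two parts of $\gamma$, a white path to $\mathsf T$, and a white path to the bottom. The last one exists because $\gamma$ is the lowest crossing.

Let $n_R$ be the number of black clusters of the configuration in $B_{2R}$ which meet both $B_R$ and $\partial B_{2R}$. If a touched central piece lies in $B_{s/2}$, then $n_R$ is strictly smaller with $B_s$ open than with $B_s$ closed. The same is true after translation.

Cover $Q$ by $C(R/s)^2$ translates of $B_{s/2}$, so that each piece lies in one of them. By (8.1), the bound on the number of pieces per disc, and translation invariance, the strict decrease of $n_R$ has probability at least $c(s/R)^{2-\alpha}/\log(R/s)$.

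Both values of $n_R$ are at most the number of black clusters crossing $B_{2R}\setminus B_R$. By Lemma 2.2, this number exceeds $C\log(R/s)$ with negligible probability. Hence, for some $m$, the disc $B_s$ is pivotal for $f=1_{\{n_R\le m\}}$ with probability at least $c(s/R)^{2-\alpha}/\log^2(R/s)$. This $f$ is increasing and admissible at scale $R$. Take $\zeta=\min\{\alpha,1\}/2$. ∎

## 9 Russo's formula below $q=1$

Let $\omega_0$ be the state of a fixed edge at the origin. Define
$$
T(r)=\sup|\operatorname{Cov}_\mu(f,\omega_0)|,\qquad N(r)=\sup\,\bigl(-\operatorname{Cov}_\mu(f,\omega_0)\bigr).
$$
The first supremum is over all pairs admissible at scale $r$, and the second is over the increasing ones. Both quantities are nonnegative and nonincreasing in $r$. In the second, it suffices to consider indicators. For $q\ge1$ we would have $N=0$. Our aim is to show that $N/T$ stays small while $r^2T(r)$ grows.

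### 9.1 One scale

**Lemma 9.1** (cf. [HTZ] Section 8)**.** *Fix $\theta>0$. There are $c_\theta>0$ and $r_\theta$ such that the following holds for $r_\theta\le r\le\rho/10$. Let $(\mu,f)$ be increasing and admissible at scale $8r$, with $f$ an indicator. Put $a(s)=\mu(B_s\text{ is pivotal})$ and $u=\mu(\mathcal P)$. Then $a(4r)\le u\le a(8r)$, and*
$$
\operatorname{Cov}_\mu(f,\omega_0)\ge c_\theta\,[T(4r)-\theta T(r)]^+\,[u-\theta a(8r)]^+-2uN(r)-o(1)T(r/2). \tag{9.1}
$$

*Proof.* The first assertion is (7.1).

$1^\circ)$ Let $\mu_1,\mu_2$ be two measures on $B_r$, and let $h$ be the density of $\mu_1$ with respect to $\mu_2$ on $B_{r/2}$. By Corollary 3.3, $h$ is a function of $\pi_{r/2}$ and equals $1+o(1)$. Hence
$$
|\mu_1(\omega_0)-\mu_2(\omega_0)|=|\operatorname{Cov}_{\mu_2}(h,\omega_0)|\le o(1)T(r/2).
$$
Conditioning on $\mathcal G$, we obtain
$$
\operatorname{Cov}_\mu(f,\omega_0)=\mu[\operatorname{Cov}_\mu(f,\omega_0\mid\mathcal G)]+o(1)T(r/2).
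$$

$2^\circ)$ Let $\mu_X$ be the measure on $B_r$ with the boundary condition induced by the ring $B_{2r}\setminus B_r$. This boundary condition is determined by $X$. For functions $g$ on $\mathcal T_X$, put
$$
\Phi_X(g)=\operatorname{Cov}_{\mu_X}(g(\tau),\omega_0),\qquad\|\Phi_X\|=\max_{0\le g\le1}\Phi_X(g).
$$
Then $\|\Phi_X\|\le T(r)$. If $g$ is nondecreasing with values in $[0,1]$, then $\Phi_X(g)\ge-N(r)$.

The boundary condition induced by $\mathcal G$ differs from that of $\mu_X$ only by wirings among the $n$ black faces of $X$. So the conditional law given $\mathcal G$ has a density $h(\tau)\in[q^n,q^{-n}]$ with respect to $\mu_X$. With $\bar f=\mu[f\mid\mathcal G]$, we have
$$
\operatorname{Cov}_\mu(f,\omega_0\mid\mathcal G)=\Phi_X\bigl(h\,(f_{\mathcal G}-\bar f)\bigr).
$$
This differs from $\Phi_X(f_{\mathcal G})$ by at most $2\min\{1,q^{-n}-1\}\,T(r)$. By Lemma 2.2, the mean of this error is $o(1)T(r)$. Therefore
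$$
\operatorname{Cov}_\mu(f,\omega_0)=\mu[\Phi_X(f_{\mathcal G})]+o(1)T(r/2)=\mu[\Phi_X(F)]+o(1)T(r/2). \tag{9.2}
$$
The first equality holds for every pair admissible at scale $4r$, increasing or not.

$3^\circ)$ Take $\kappa$ from Lemma 6.1 and put $\mathfrak m=\phi[\|\Phi_X\|;\ X\text{ is }\kappa\text{-separated}]$. By Proposition 3.1, the conditional law of $X$ given the outside of $B_{4r}$ is within $o(1)$ of its law under $\phi$. Taking the supremum in the first equality of (9.2), we find
$$
T(4r)\le\mathfrak m+\theta T(r)+o(1)T(r/2). \tag{9.3}
$$

$4^\circ)$ Off $\mathcal P$ we have $\Phi_X(F)=0$. On $\mathcal P$ we have $\Phi_X(F)\ge-N(r)$.

Suppose moreover that $X$ and $Y$ are $\kappa$-separated, and let $g$ attain $\|\Phi_X\|$. By Lemma 7.1, the function $F-c(\kappa)g$ is still nondecreasing. It takes values in $[-1,1]$, so
$$
\Phi_X(F)\ge c(\kappa)\|\Phi_X\|-2N(r).
$$
Average this, first over $X$ given $Y$. By (9.2),
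$$
\operatorname{Cov}_\mu(f,\omega_0)\ge c(\kappa)\,\mathfrak m\;\mu(\mathcal P,\ Y\text{ is }\kappa\text{-separated})-2uN(r)-o(1)T(r/2).
$$
Pivotality of $B_{8r}$ is determined outside $B_{8r}$. So by (7.1) and Lemma 6.1, the probability on the right is at least $u-\theta a(8r)$. Together with (9.3), this proves (9.1). ∎

### 9.2 All scales

**Proposition 9.2.** *There is an $M$, depending only on $c_0$, with the following property. Put $r_j=1000M^j$. For every $\eta>0$ there are $c_\eta>0$ and $j_0$ such that, for small $\varepsilon$ and all $j\ge j_0$ with $r_j\le\rho/10$,*
$$
\operatorname{Cov}_\mu(f,\omega_0)\ge c_\eta(2M^{-2})^j
$$
*whenever $(\mu,f)$ is increasing and admissible at scale $2r_j$, $f$ is an indicator, and $B_{r_j}$ is pivotal with probability at least $\eta$.*

*Proof.* We choose $M$ large, then $\lambda$ small, then $\varepsilon$ small. We prove by induction, as long as $r_j\le\rho/10$, that
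$$
(\mathrm a_j)\quad T(r_j)\ge2M^{-2}T(r_{j-1}),\qquad\qquad(\mathrm b_j)\quad N(r_j)\le\lambda T(r_j).
$$

$1^\circ)$ *The start.* At any bounded scale, (2.2) gives $N=o(1)$, while $T$ is bounded below. So $(\mathrm b_j)$ holds for any bounded range of $j$.

Apply Lemma 8.1 with $s=r_0$ and $R=2r_1$. By (2.1), some edge $e$ of $B_{r_0}$ is pivotal for $f$ with probability at least $cM^{-2+\zeta}$. By (2.2), $\operatorname{Cov}_\mu(f,\omega_e)$ is a quarter of this probability, up to $o(1)$. Recentring at $e$, we get $T(r_1)\ge2M^{-2}$ for large $M$. Since $T\le1$, this gives $(\mathrm a_1)$.

Now assume $(\mathrm a_j)$ and $(\mathrm b_{j-1})$. For $2r_{j-1}\le r\le r_j$ they imply
$$
T(r/2)\le M^2T(r_j),\qquad N(r)\le\lambda M^2T(r_j). \tag{9.4}
$$

$2^\circ)$ *Proof of $(\mathrm a_{j+1})$.* Put $s=r_jM^{-\zeta/4}$, and take $(\mu,f)$ from Lemma 8.1 with $R=r_{j+1}$. For large $M$,
$$
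a(s)\ge cM^{-2+\zeta/2}\ge M^{-2}.
$$
Consider the scales $r=8^is$ with $0\le i<m$, where $m=\lfloor\frac\zeta4\log_8M\rfloor$. By monotonicity and (9.4),
$$
\prod_{r}\frac{T(r)}{T(4r)}\cdot\frac{a(8r)}{a(4r)}\le\frac{T(s)}{T(r_j)}\cdot\frac1{a(s)}\le M^4 .
$$
All these ratios are at least $1$. So at one of these scales, both ratios are at most $M^{4/m}\le8^{20/\zeta}$.

Apply Lemma 9.1 at this scale with $\theta=\frac12\,8^{-20/\zeta}$. This $\theta$ does not depend on $M$, and $r\ge r_\theta$ when $M$ is large. The two brackets in (9.1) are at least $T(r_j)/2$ and $a(s)/2$. Hence
$$
T(r_{j+1})\ge\bigl(c'M^{-2+\zeta/2}-2\lambda M^2-o(1)\bigr)T(r_j),
$$
where $c'$ does not depend on $M$. Fix $M$ with $c'M^{\zeta/2}\ge4$. If $\lambda\le M^{-4}/2$, then $(\mathrm a_{j+1})$ follows.

$3^\circ)$ *Proof of $(\mathrm b_{j+1})$.* We may assume $\eta\le M^{-4}/8$. Apply Lemma 9.1 with $\theta=\eta M^{-2}/2$ and $r=r_j/4$. Choose $j_0$ so that $r\ge r_\theta$ for $j\ge j_0$; smaller $j$ are covered by $1^\circ$.

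Let $(\mu,f)$ be increasing and admissible at scale $2r_j$, with $f$ an indicator. If $u\ge\eta$, then (9.1) and (9.4) give
$$
\operatorname{Cov}_\mu(f,\omega_0)\ge\Bigl(\frac{c_\theta\eta}{4}-2\lambda M^2-o(1)\Bigr)T(r_j)\ge\frac{c_\theta\eta}{8}\,T(r_j), \tag{9.5}
$$
provided that $\lambda$ is small. If $u<\eta$, they give
$$
\operatorname{Cov}_\mu(f,\omega_0)\ge-\bigl(2\eta\lambda M^2+o(1)\bigr)T(r_j)\ge-\lambda M^{-2}T(r_j).
$$
By $(\mathrm a_{j+1})$, the last expression is at least $-\lambda T(r_{j+1})$. This proves $(\mathrm b_{j+1})$ and completes the induction.

Finally, $T(r_j)\ge(2M^{-2})^j$, and $u\ge a(r_j)$. So (9.5) proves the proposition. ∎

## 10 Proof of Theorem 1.1

Let $\psi_{k,p}$ be the random-cluster measure on the torus of side $2^k$. Let $A$ be the event that some black cycle has nonzero horizontal winding number, and put
$$
g_k(p)=\psi_{k,p}(A).
$$
A white cycle winding once vertically excludes $A$. If $A$ fails, then there is a non-contractible white cycle. The event $A$ is increasing, and it depends on a disc only through the partition of its boundary vertices. Thus Proposition 9.2 can be applied at *every* edge of the torus.

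$1^\circ)$ *Choice of constants.* Choose an absolute constant $b_0\le\frac13$ with the following property. If $D_R^{\rm b}$ has probability at most $2b_0$ under every measure on $B_{20R}$, then
$$
\phi^\xi_{\Lambda,p,q}(\mathcal A_n)\le Ce^{-cn/R}, \tag{10.1}
$$
with absolute constants, and similarly for $D^{\rm w}_R$ and $\mathcal A_n^*$.

This is the usual Peierls argument. On $\mathcal A_n$ there is a chain of $m\ge cn/R$ neighbouring points of $R\mathbf Z^2$ at which the translates of $D_R^{\rm b}$ occur. There are at most $9^m$ such chains, and a fixed fraction of the points of a chain are $50R$ apart.

Suppose that $(\mathrm C_{2^k})$ holds, and put $R=2^{k+1}/100$. Lemma 5.1, applied to closed tubes on the torus, gives an absolute constant $a_0>0$ such that
$$
\phi(D_R^{\rm b})\ge b_0\ \Rightarrow\ g_{k+1}\ge a_0,\qquad\phi(D_R^{\rm w})\ge b_0\ \Rightarrow\ g_{k+1}\le1-a_0. \tag{10.2}
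$$

Conversely, a non-contractible cycle forces one of boundedly many translates of $D^{\rm b}_R$ or $D_R^{\rm w}$, according to its colour. So if $a_0\le g_{k+1}\le1-a_0$, Proposition 3.1 bounds $\phi(D^{\rm b}_R)$ and $\phi(D_R^{\rm w})$ below by an absolute constant. Lemma 5.1 then bounds below the probabilities of circuits of both colours for $2^k\le r\le2^{k+1}$. These bounds do not depend on $c_0$. We can therefore fix $c_0$ so that
$$
(\mathrm C_{2^k})\ \text{ and }\ a_0\le g_{k+1}\le1-a_0\quad\Longrightarrow\quad(\mathrm C_{2^{k+1}}). \tag{10.3}
$$

We also take $c_0$ so small that, for Bernoulli$(\frac12)$ percolation, the circuit probabilities are at least $3c_0$ at all scales [R]. This fixes $M$.

Let $k_0$ be large. By (2.2), $(\mathrm C_{2^{k_0}})$ holds on all of $I_0$ when $\varepsilon$ is small. Put $I_{k_0}=I_0$, and for $k\ge k_0$ define
$$
I_{k+1}=\{p\in I_k:\ a_0\le g_{k+1}(p)\le1-a_0\}.
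$$
By (10.3), $(\mathrm C_{2^k})$ holds for every $p\in I_k$.

$2^\circ)$ *The point $p_{\rm sd}$ belongs to every $I_k$.* Suppose $p_{\rm sd}\in I_k$. At $p_{\rm sd}$, the dual of the free measure on a box is the wired measure on the dual box. By Proposition 3.1, both are within $o(1)$ of $\phi$ in the middle of the box.

Hence a self-dual rectangle of size $2R$ has a black horizontal crossing with $\phi$-probability $\frac12+o(1)$, and otherwise it has a white vertical one. So $\phi(D_R^{\rm b})$ and $\phi(D^{\rm w}_R)$ are at least $b_0$. By (10.2), $p_{\rm sd}\in I_{k+1}$.

$3^\circ)$ *The function $g_{k+1}$ increases steeply on $I_k$.* Let $p\in I_k$, and choose $j$ with $r_j\le2^k/100<r_{j+1}$.

On the torus of side $2^{k+1}$, take two disjoint rectangles of width $r_j/10$ which leave $B_{r_j}$ and return to it, one going horizontally around the torus and the other vertically. If the first is crossed lengthwise in black and the second in white, then $B_{r_j}$ is pivotal for $A$. By Lemma 5.1 this has probability at least some $\eta>0$ depending only on $c_0$ and $M$.

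We take $k_0$ so large that $j\ge j_0$ for this $\eta$. Proposition 9.2 applies at each edge, and therefore
$$
g_{k+1}'(p)=\frac1{p(1-p)}\sum_e\operatorname{Cov}_{\psi_{k+1,p}}(1_A,\omega_e)\ge c\,4^k(2M^{-2})^j\ge c'\,2^{k/\bar\nu},
$$
where $\bar\nu=\log_2M$. By induction, every $I_k$ is an interval, $g_{k+1}$ is strictly increasing on $I_k$, and
$$
|I_k|\le C2^{-k/\bar\nu}. \tag{10.4}
$$

$4^\circ)$ *Conclusion.* Let $p\in I_0$ with $p<p_{\rm sd}$. By (10.4) and $2^\circ$, there is a $k$ with $p\in I_k\setminus I_{k+1}$, and
$$
2^k\le C(p_{\rm sd}-p)^{-\bar\nu}.
$$
Both $p$ and $p_{\rm sd}$ lie in the interval $I_k$, so $g_{k+1}(p)<g_{k+1}(p_{\rm sd})\le1-a_0$. As $p\notin I_{k+1}$, we must have $g_{k+1}(p)<a_0$.

By (10.2), $\phi(D_R^{\rm b})<b_0$ for $R=2^{k+1}/100$. By Proposition 3.1, the probability of $D^{\rm b}_R$ is then at most $2b_0$ under every measure on $B_{20R}$. Now (10.1) gives statement 1. For $p>p_{\rm sd}$ we find in the same way that $g_{k+1}(p)>1-a_0$, and statement 2 follows.

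At $p_{\rm sd}$, the hypothesis $(\mathrm C_\rho)$ holds for every $\rho$. By Lemma 5.1, each of $c\log n$ disjoint annuli in $[-n,n]^2$ contains a circuit of a prescribed colour with probability at least $c$, conditionally on its complement. This gives statement 3.

These bounds pass to every limit measure and to all translates. For $p\le p_{\rm sd}$ they exclude an infinite open cluster. For $p>p_{\rm sd}$, statement 2 and the Borel–Cantelli lemma show that only finitely many dual-open circuits surround the origin. Hence there is an infinite open cluster. ∎
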